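\documentclass[12pt,a4paper]{article}
\usepackage{amsfonts,amssymb,amsmath,amsthm,enumerate}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\newcommand{\E}{\mathbb E}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\D}{\mathcal D}
\newcommand{\OO}{\mathcal O}
\newcommand{\Prob}{{\rm Prob}}
\newcommand{\Var}{{\rm Var}}
\newcommand{\eps}{\varepsilon}

\title{The Gaussian Unitary Ensemble in the six--vertex model on arbitrary domains}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We prove that the GUE--corners process governs the six--vertex model next to three consecutive
straight sides of a domain, whatever the shape and the boundary conditions of the rest of the
domain. The result is unconditional for $\Delta<2ab/(a^2+b^2)$, a range which includes square ice.
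It extends to all $\Delta\le 1$ whenever the fluctuations have order $\sqrt N$.
\end{abstract}

\section{Introduction}

A configuration of the \emph{six--vertex model} on a finite set $\D\subset\Z^2$ declares every edge
touching $\D$ to be occupied or empty. At each vertex of $\D$, as many occupied edges must arrive
from the left and from below as leave to the right and upwards, so that the occupied edges form
up--right paths. A vertex has type $a$ if its four edges are in the same state, type $b$ if a single
path goes straight through it, and type $c$ if a single path turns there. Edges with exactly one
endpoint in $\D$ are \emph{boundary edges}. By a \emph{domain} we mean a set $\D$ with prescribed
states of the boundary edges, for which at least one configuration exists. Given $a,b,c>0$, the
probability of a configuration is proportional to the product of the weights $a$, $b$, $c$ of its
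vertices. As usual, we set
$$
 \Delta=\frac{a^2+b^2-c^2}{2ab}.
$$

The most studied domain is the square in which paths enter through all the left edges and exit
through all the top ones. These are the domain wall boundary conditions (DWBC); the $c$--vertices
are then the non-zero entries of an alternating sign matrix (ASM). Near a side of this square the
paths fluctuate like eigenvalues of Gaussian Hermitian matrices. This was proved in \cite{JN} for
$\Delta=0$, in \cite{G}, building on \cite{GP}, for uniformly random ASMs, and in \cite{GL} for all
$\Delta<1$. The last two results rest on the Izergin--Korepin determinant, which is a special
feature of DWBC.

The random matrix limit is expected to be \emph{universal}, that is, insensitive to the domain, see
\cite{OR} and the discussions in \cite{G}, \cite{GL}, \cite{GNi}. For lozenge tilings this was
established by Aggarwal and Gorin \cite{AG} with the help of Schur functions. For the six--vertex
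model in a general domain neither a determinantal structure nor a formula for the partition
function is available. Our goal is to prove universality in this setting.

We say that a domain has a \emph{base} of size $M\times N$ if it contains the rectangle
$\{1,\dots,M\}\times\{1,\dots,N\}$, and the edges crossing the left, bottom and right sides of this
rectangle are boundary edges, occupied on the left side and empty on the other two. Nothing is
assumed about the rest of the domain: it may have any size and shape, it may have holes, and its
boundary conditions are arbitrary. For $k\le N$, exactly $k$ paths leave the $k^{th}$ row of the
base upwards. We denote their positions by $\lambda^k=(\lambda^k_1<\dots<\lambda^k_k)$. These
numbers interlace, $\lambda^{k}_i\le\lambda^{k-1}_i\le\lambda^{k}_{i+1}$, and so they form a
\emph{monotone triangle}.

Let $G$ be an infinite random Hermitian matrix whose top--left $k\times k$ corner has density
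proportional to $\exp(-{\rm Trace}(X^2)/2)$ for every $k$. This is the Gaussian Unitary Ensemble
(GUE). The array formed by the ordered eigenvalues of all these corners is the \emph{GUE--corners
process}. Our main result is as follows.

\begin{theorem}\label{theorem_main}
 Fix $A\ge 1$ and weights $a,b,c>0$ such that
 \begin{equation}\label{eq_range}
  \Delta<\frac{2ab}{a^2+b^2}.
 \end{equation}
 For each $N$ take any domain with a base of size $M_N\times N$, where $M_N\le AN$. Let $m_N$ and
 $s_N^2$ be the mean and the variance of $\lambda^1_1$.
 \begin{enumerate}
  \item There is $C=C(a,b,c,A)$ such that $N/C\le s_N^2\le CN$ for all large $N$.
  \item As $N\to\infty$, the array
  \begin{equation}\label{eq_rescaled}
   \frac{\lambda^k_i-m_N}{s_N},\qquad 1\le i\le k,
  \end{equation}
  converges to the GUE--corners process in the sense of finite-dimensional distributions.
 \end{enumerate}
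\end{theorem}

Condition \eqref{eq_range} holds if $\Delta\le0$, if $c\ge\max(a,b)$, and if $a=b$ and $\Delta<1$.
It is used only for the lower bound on the variance, and the rest of the argument gives more.

\begin{theorem}\label{theorem_general}
 Replace \eqref{eq_range} in Theorem \ref{theorem_main} by $\Delta\le 1$. Then the bound
 $s_N^2\le CN$ still holds, and part 2 holds whenever $\liminf s_N^2/N>0$.
\end{theorem}

\noindent{\bf Remark.} We expect the hypothesis $\liminf s_N^2/N>0$ to be automatic for all
$\Delta<1$. We have not proved this for $2ab/(a^2+b^2)\le\Delta<1$, a range which is non-empty only
if $a\ne b$. For $\Delta>1$ it fails already for DWBC, see \cite{GL}. The ratios $m_N/N$ and
$s_N^2/N$ depend on the domains and need not converge, and we do not compute them.

\medskip

When the domain is the base itself, Theorem \ref{theorem_main} concerns monotone triangles with an
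arbitrary prescribed row $\lambda^N$. The row $(1,2,\dots,N)$ with $a=b=c$ is the case treated in
\cite{G}, where $m_N=(N+1)/2$ and $s_N^2\sim 3N/8$. As there, the limit has distinct coordinates,
so with probability tending to $1$ the $k^{th}$ row contains the maximal number $2k-1$ of
$c$--vertices.

Outside DWBC and the free fermion case, the GUE--corners process was previously found in the
six--vertex model for special integrable boundary conditions with $\Delta>1$, see \cite{D},
\cite{DR}. The recent determination of the limit shape \cite{BuO} and of the edge fluctuations
\cite{Li} of ASMs also concerns DWBC. In general domains, the uniqueness of the limit shape is known
for $c\ge\max(a,b)$, where the height function is stochastically monotone \cite{LT}. We use neither
monotonicity nor a limit shape.

We follow the strategy proposed by Okounkov and Reshetikhin \cite{OR}. Any scaling limit has a Gibbs
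property, and therefore comes from a unitarily invariant infinite matrix. By \cite{P}, \cite{OV},
such a matrix is a GUE with a random shift and a random scale, plus rank one terms. We exclude the
rank one terms by means of the Yang--Baxter equation. Perturbed rows serve as a generating function,
as in \cite{GP}, \cite{D}, \cite{GL}, but we do not evaluate it. We estimate it by moving these rows
through the whole base. We then show that the shift and the scale are deterministic by means of an
exchange inequality, valid in every domain. For $|\Delta|\le1$ it comes from stable polynomials,
which were applied to Eulerian orientations in \cite{SV}, \cite{BC}. For $\Delta\le0$ it comes from
cluster swapping in the spirit of \cite{S}.

\medskip

Section \ref{Section_Gibbs} deals with Gibbs measures on monotone triangles and their continuous
limits, and gives a criterion for the GUE. The exchange inequality is proved in Section
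\ref{Section_exchange}, tightness in Section \ref{Section_tightness}, and the lower bound on the
variance in Section \ref{Section_variance}. Section \ref{Section_proof} completes the proofs of both
theorems.

\section{Gibbs measures on monotone triangles}\label{Section_Gibbs}

From now on we normalize the weights to be $(1,t,c)$, so that $c^2=1+t^2-2\Delta t$. We write
$M=M_N$ and note that $N\le M\le AN$. The letters $C$ and $\kappa$ stand for large and small
positive constants, which depend only on $t$, $\Delta$, $A$ unless stated otherwise. For a tuple
$\lambda$ we set $|\lambda|=\sum_i\lambda_i$ and $V(\lambda)=\prod_{i<j}(\lambda_j-\lambda_i)$.

\subsection{Weights of monotone triangles}

Let $\Psi_j=|\lambda^j|-|\lambda^{j-1}|$. Let $n_a^j$ be the number of $i$ with
$\lambda^{j-1}_i=\lambda^j_i$, and let $n_b^j$ be the number of $i$ with
$\lambda^{j-1}_i=\lambda^j_{i+1}$.

\begin{lemma}\label{lemma_weight}
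 The $j^{th}$ row of the base contains $\Psi_j-j+2n_b^j$ vertices of type $b$ and
 $2j-1-2n_a^j-2n_b^j$ vertices of type $c$. Hence, the weight of the first $k$ rows is
 \begin{equation}\label{eq_weight}
  t^{\,\sum_i(\lambda^k_i-i)}\; t^{2n_b}\, c^{\,k^2-2n_a-2n_b},\qquad
  n_a=\sum_{j\le k}n_a^j,\quad n_b=\sum_{j\le k}n_b^j.
 \end{equation}
\end{lemma}
\begin{proof}
 In row $j$ the paths run from $0$ to $\lambda^j_1$ and from $\lambda^{j-1}_i$ to
 $\lambda^j_{i+1}$. These $j$ runs have total length $\Psi_j$. A run of length $\ell\ge1$ contains
 $\ell-1$ vertices of type $b$, and a run of length $0$ is itself such a vertex. The $c$--vertices
 are the points which belong to exactly one of $\lambda^{j-1}$ and $\lambda^j$.
\end{proof}

For a $k$--tuple $\lambda$, let $F_\lambda$ be the sum of \eqref{eq_weight} over all triangles with
$\lambda^k=\lambda$. For $k<N$, let $U_k(\lambda)$ be the partition function of the domain from
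which the first $k$ rows of the base are removed, with paths entering row $k+1$ from below at the
positions $\lambda$. Then $\Prob(\lambda^k=\lambda)$ is proportional to $F_\lambda U_k(\lambda)$.
Given $\lambda^k$, the lower levels have distribution proportional to \eqref{eq_weight}. This is the
discrete \emph{Gibbs property}.

Summing over $\lambda^1_1$, we find
\begin{equation}\label{eq_F2}
 F_{(x,y)}=t^{x+y-3}c^2\varphi(y-x),\qquad \varphi(d)=c^2(d-1)+1+t^2 .
\end{equation}
Note that $\kappa d\le\varphi(d)\le Cd$ for $d\ge1$. Next, fix $k$ and $\eps>0$, and suppose that
all the gaps of $\lambda$ lie between $\eps L$ and $L/\eps$. As $L\to\infty$, only a vanishing
fraction of the triangles have $n_a+n_b>0$. The volume of the polytope of real interlacing arrays
with top row $\lambda$ is proportional to $V(\lambda)$. Therefore, uniformly in such $\lambda$,
\begin{equation}\label{eq_Fk}
 F_\lambda=C_k\, t^{|\lambda|}\,V(\lambda)\,(1+o(1)),\qquad C_k=C_k(t,\Delta)>0.
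\end{equation}

\subsection{The continuous limit}

For a real tuple $\xi=(\xi_1\le\dots\le\xi_k)$, let $\OO_\xi$ be the joint law of the eigenvalues of
the corners of $u\,{\rm diag}(\xi)u^{-1}$, where $u\in U(k)$ is Haar distributed. It depends
continuously on $\xi$. When the $\xi_i$ are distinct, it is the uniform measure on interlacing
arrays with top row $\xi$, see \cite[Proposition 4.7]{Bar}.

\begin{lemma}\label{lemma_limit}
 Fix $k$. Let $\lambda(n)$ be strictly increasing integer $k$--tuples such that
 $(\lambda(n)-z_n)/L_n\to\xi$, where $z_n\in\R$ and $L_n\to\infty$. Sample a triangle with top row
 $\lambda(n)$ according to \eqref{eq_weight}, subtract $z_n$ and divide by $L_n$. The result
 converges in distribution to $\OO_\xi$.
\end{lemma}
\begin{proof}
 Given the other entries of an interlacing array, an entry below the top row can vary in an interval
 $[l,r]$. Let $T$ be the Markov operator which replaces this entry by $(1-\tau)l+\tau r$, with
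 $\tau$ uniform on $[0,1]$. There is one such operator for each entry, and it maps continuous
 functions to continuous functions.

 In the discrete model, \eqref{eq_weight} gives the same weight to all the values strictly between
 $l$ and $r$. Each endpoint is either forbidden or has a comparable weight. Hence, every
 subsequential limit is invariant under all the operators $T$. The measure $\OO_\xi$ is also
 invariant: this is clear for distinct $\xi_i$, and follows in general by continuity.

 It remains to show that the invariant measure with top row $\xi$ is unique. Run two arrays with the
 same variables $\tau$. Their distance in the supremum norm never increases. Update the entries in
 sweeps, in which each entry comes after those that bound it from above. Sooner or later there is a
 sweep in which all the $\tau$'s exceed $1-\eps$. After it, both arrays are within $O(\eps)$ of the
 maximal array with top row $\xi$. Thus, their distance tends to $0$ almost surely.
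\end{proof}

We call an infinite random array $(\xi^k_i)_{1\le i\le k}$ \emph{Gibbs} if, for each $k$, the
conditional law of its first $k$ levels given $\xi^k$ is $\OO_{\xi^k}$.

\begin{lemma}\label{lemma_mixture}
 Let $\xi$ be a Gibbs array such that $2\xi^1_1-\xi^2_1-\xi^2_2$ has finite exponential moments of
 all orders. Then $\xi$ is distributed as the eigenvalues of the corners of
 $\mu\,{\rm Id}+\sqrt v\,G$, where the random pair $(\mu,v)\in\R\times[0,\infty)$ is independent of
 $G$.
\end{lemma}
\begin{proof}
 By the Gibbs property, the laws of the matrices $u\,{\rm diag}(\xi^k)u^{-1}$, $k\ge1$, are
 consistent. They define an infinite Hermitian matrix $X$ whose law is invariant under conjugation
 by every $U(k)$, and whose corners have eigenvalues distributed as $\xi$. By the classification
 theorem of Pickrell and Olshanski--Vershik (\cite{P}, \cite{OV}; see also \cite{BO}), the law of
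 any such matrix is a mixture of the laws of
 $$
  \mu\,{\rm Id}+\sqrt v\,G+\sum_j\alpha_j(\zeta_j\zeta_j^*-{\rm Id}),\qquad
  \mu\in\R,\quad v\ge0,\quad \sum_j\alpha_j^2<\infty.
 $$
 Here the $\zeta_j$ are independent infinite vectors of i.i.d.\ standard complex Gaussians.

 We have $2\xi^1_1-\xi^2_1-\xi^2_2=X_{11}-X_{22}$. Given the parameters, this variable contains as
 an independent summand $\alpha_j$ times the difference of two standard exponential variables. If
 $\alpha_j\neq0$, its exponential moments of order at least $1/|\alpha_j|$ are infinite. So all the
 $\alpha_j$ vanish almost surely.
\end{proof}

\subsection{A criterion for the GUE}

For sets of reals, $I<J$ means that every point of $I$ is smaller than every point of $J$. Take
$k\ge2$ and intervals $I_1<\dots<I_{k-2}<I<J$. For a measure $\nu$ on increasing $k$--tuples, write
$$
 \nu[I,J]=\nu\big(\xi_i\in I_i\text{ for }i\le k-2,\ \ \xi_{k-1}\in I,\ \ \xi_k\in J\big).
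$$
Define $\nu[I,I]$ and $\nu[J,J]$ in the same way, with both of the last two coordinates in $I$,
respectively in $J$. The \emph{exchange inequality} is the statement
\begin{equation}\label{eq_exchange}
 \nu[I,I]\;\nu[J,J]\le\nu[I,J]^2 .
\end{equation}

\begin{proposition}\label{proposition_criterion}
 Let $\xi$ be the eigenvalues of the corners of $\mu\,{\rm Id}+\sqrt v\,G$, where $(\mu,v)$ is
 independent of $G$ and $v>0$ almost surely. Suppose that for every $k\ge2$ and every continuous
 function $p>0$, the measure
 \begin{equation}\label{eq_nu}
  \nu(d\xi)=\frac{\prod_i p(\xi_i)}{V(\xi)}\;\Prob(\xi^k\in d\xi)
 \end{equation}
 satisfies \eqref{eq_exchange} for all compact intervals. Then $\mu$ and $v$ are deterministic.
\end{proposition}
\begin{proof}
 Let $\pi$ be the law of $(\mu,v)$. By the formula for the GUE eigenvalue density, $\nu$ has density
 proportional to $V(\xi)\rho_k(\xi)\prod_ip(\xi_i)$, where
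 $$
  \rho_k(\xi)=\int v^{-k^2/2}\exp\Big(-\frac1{2v}\sum_{i=1}^k(\xi_i-\mu)^2\Big)\,\pi(d\mu,dv).
 $$

 We begin with $v$. Let $\mathcal V\subset(0,\infty)$ be the support of its law, and set
 $$
  \psi(s)=\sup_{v\in\mathcal V}\Big(-\frac s{2v}-\frac12\log v\Big),\qquad s>0.
 $$
 This function is convex, and $\psi(s)\le-\frac12-\frac12\log s$. Fix $s,r>0$, take $p\equiv1$, and
 let $k\to\infty$ with
 $$
  I_1=[-\sqrt s\,k-1,-\sqrt s\,k],\qquad I=[1,2],\qquad J=[\sqrt r\,k,\sqrt r\,k+1].
 $$
 For $I_2,\dots,I_{k-2}$ take any disjoint subintervals of $[-1,0]$ of positive length.

 Consider a tuple $\xi$ contributing to one of the three terms of \eqref{eq_exchange}, and let
 $j\in\{0,1,2\}$ be the number of its coordinates in $J$. Its average $\bar\xi$ is $O(1)$, and
 $$
  \sum_i(\xi_i-\mu)^2=Q+k(\bar\xi-\mu)^2,\qquad Q=\sum_i(\xi_i-\bar\xi)^2=k^2(s+jr)+O(k).
 $$
 It follows that $\rho_k(\xi)=\exp\big(k^2\psi(s+jr)+o(k^2)\big)$ uniformly in $\xi$. Indeed, for the
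 upper bound we drop the term $k(\bar\xi-\mu)^2$. For the lower bound we restrict the integral to
 bounded $\mu$ and to $v$ near a given point of $\mathcal V$.

 The factor $V(\xi_2,\dots,\xi_{k-2})$ has the same positive integral in all three terms. The other
 factors of $V(\xi)$, integrated over $\xi_1,\xi_{k-1},\xi_k$, contribute $e^{O(k\log k)}$. Hence,
 \eqref{eq_exchange} gives
 $$
  \psi(s)+\psi(s+2r)\le2\psi(s+r).
 $$
 So $\psi$ is affine. For each $v\in\mathcal V$, the line $s\mapsto-\frac s{2v}-\frac12\log v$ lies
 below $\psi$ and touches it at $s=v$, so it coincides with $\psi$. Therefore, $\mathcal V$ is a
 single point.

 Now that $v$ is constant, take $k=2$ and $p(x)=e^{x^2/2v}$. The density of $\nu$ is proportional to
 $(\xi_2-\xi_1)\Lambda(\xi_1+\xi_2)$, where $\Lambda(y)=\E\, e^{(y\mu-\mu^2)/v}$. If $\mu$ is not
 deterministic, choose $\mu_1<\mu_2$ such that the events $\mu\le\mu_1$ and $\mu\ge\mu_2$ both have
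 positive probability. Up to positive constant factors, $\Lambda(y)\ge e^{y\mu_2/v}$ and
 $\Lambda(-y)\ge e^{-y\mu_1/v}$ for $y>0$. Let $I=[-R-1,-R]$ and $J=[R,R+1]$ with $R\to\infty$. The
 left side of \eqref{eq_exchange} grows at least as $e^{2R(\mu_2-\mu_1)/v}$, while the right side is
 $O(R^2)$. This is a contradiction.
\end{proof}

\section{The exchange inequality}\label{Section_exchange}

In this section we show that \eqref{eq_exchange} holds before any limit is taken. It is the only
information about the far part of the domain that we need.

\begin{proposition}\label{proposition_exchange}
 Let $\Delta\le1$, $2\le k<N$ and $p:\Z\to[0,\infty)$. In any domain with a base of size
 $M\times N$, the measure $\nu(\lambda)=U_k(\lambda)\prod_ip(\lambda_i)$ satisfies
 \eqref{eq_exchange} for all intervals $I_1<\dots<I_{k-2}<I<J$.
\end{proposition}

Let $\D'$ be the domain without the first $k$ rows of the base. We call the $M$ edges entering row
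$k+1$ from below \emph{free}. Orient occupied edges up or to the right, and empty edges down or to
the left. Every vertex then has two incoming and two outgoing edges. Denote its four edges by $N$,
$E$, $S$, $W$, after the points of the compass. The incoming pair is $\{W,S\}$ or $\{E,N\}$ for type
$a$, it is $\{W,N\}$ or $\{E,S\}$ for type $b$, and it is $\{W,E\}$ or $\{S,N\}$ for type $c$.

\begin{proof}[Proof of Proposition \ref{proposition_exchange} for $|\Delta|\le1$]
 A polynomial is \emph{stable} if it is identically zero, or does not vanish when all its variables
 have positive imaginary parts. Stability is preserved by products, by derivatives in directions with
 non-negative coordinates, by setting a variable to $0$, by multiplying variables by positive
 numbers, and by identifying variables, see \cite[Section 2]{W}.

 Attach to each vertex the quadratic form
 $$
  q(X)=a(X_WX_S+X_EX_N)+b(X_WX_N+X_EX_S)+c(X_WX_E+X_SX_N).
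 $$
 The eigenvalues of its matrix are proportional to $a+b+c$, $a-b-c$, $b-a-c$ and $c-a-b$. The
 condition $|\Delta|\le1$ means that $|a-b|\le c\le a+b$, so exactly one of them is positive. This
 implies that $q$ is stable, cf.\ \cite{COSW}. Indeed, suppose that $q(X+\mathbf iY)=0$ for real
 vectors $X$, $Y$, where $Y$ has positive coordinates. Then $X$ and $Y$ are orthogonal with respect
 to $q$, and $q(X)=q(Y)>0$. So $q$ is positive definite on a plane, which is impossible.

 Multiply these forms over all the vertices of $\D'$, using a separate variable for each half-edge.
 For an inner edge with variables $X'$ and $X''$, apply $\partial_{X'}+\partial_{X''}$ and then set
 $X'=X''=0$. This keeps the terms in which the edge is incoming at exactly one of its ends. For a
 prescribed boundary edge, differentiate in its variable if it is incoming, and set the variable to
 $0$ otherwise. Only the variables $X_1,\dots,X_M$ of the free edges remain, and we conclude that
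 $$
  \sum_\lambda U_k(\lambda)X_{\lambda_1}\cdots X_{\lambda_k}
 $$
 is stable.

 Substitute $X_x=p(x)Y_i$ for $x\in I_i$, $X_x=p(x)\alpha$ for $x\in I$, $X_x=p(x)\beta$ for
 $x\in J$, and $X_x=0$ for the other $x$. Differentiate once in each $Y_i$, and then set all $Y_i$
 to $0$. We obtain the stable polynomial
 $$
  \alpha^2\nu[I,I]+\alpha\beta\,\nu[I,J]+\beta^2\nu[J,J].
 $$
 Every non-real number is a ratio of two points of the upper half-plane, so the discriminant of this
 polynomial is non-negative. This implies \eqref{eq_exchange}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{proposition_exchange} for $\Delta\le0$]
 Let $z$ and $z'$ be two tuples in $I_1\times\dots\times I_{k-2}$. Take $x_1<x_2$ in $I$ and
 $x_3<x_4$ in $J$. We claim that
 \begin{equation}\label{eq_swap}
  U_k(z,x_1,x_2)\,U_k(z',x_3,x_4)\le U_k(z,x_1,x_3)\,U_k(z',x_2,x_4).
 \end{equation}
 Multiplying by the values of $p$ and summing then gives \eqref{eq_exchange}.

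 Let $(\omega,\omega')$ be a pair of configurations counted by the left side of \eqref{eq_swap}.
 Their difference is a flow with zero divergence on $\D'$, which vanishes on the prescribed boundary
 edges. Extend it along the removed row $k$ to a finitely supported flow on $\Z^2$ with zero
 divergence. Such a flow is the rotated gradient of an integer function $h$ on the faces of $\Z^2$.
 We normalize $h$ so that, on a face between rows $k$ and $k+1$ of the base, it equals the number of
 entering paths of $\omega$ to the left of the face minus the same number for $\omega'$.

 An edge on which $\omega$ and $\omega'$ disagree separates two values $j$ and $j+1$ of $h$. We call
 $j$ its \emph{level}. The only free edges of level $1$ are $x_2$ and $x_3$.

 Next we link the disagreement edges at each vertex. If there are two of them, we link them. If there
 are four, then $\omega$ and $\omega'$ have the same type at this vertex. For type $a$ we link $W$
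 with $N$, and $S$ with $E$. For type $b$ we link $W$ with $S$, and $N$ with $E$. For type $c$ we
 split the joint weight as
 $$
  c^2=a^2+b^2+(c^2-a^2-b^2),
 $$
 where the last term is non-negative since $\Delta\le0$. The first two terms correspond to the two
 pairings just described, and the third one to linking all four edges. In every case the linked edges
 have the same level, and half of them are incoming in $\omega$.

 The left side of \eqref{eq_swap} is now a sum over pairs with links. Consider the cluster of linked
 edges which contains $x_2$. It has as many edges entering $\D'$ as leaving it, and all its edges
 have level $1$. Hence, the free edges in it are exactly $x_2$ and $x_3$.

 Exchange $\omega$ and $\omega'$ on this cluster and keep the links. At a vertex where all the
 disagreement edges are reversed, the two configurations are simply interchanged. Reversing only one
 of two linked pairs changes type $a$ or $b$ into type $c$ with the same pairing, or conversely. So
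 the weight of the pair with links is preserved. The operation is injective, since repeating it
 restores the original pair. Its result is counted by the right side of \eqref{eq_swap}.
\end{proof}

\section{Tightness}\label{Section_tightness}

This section is devoted to the following estimates.

\begin{proposition}\label{proposition_tightness}
 Let $\Delta\le1$ and let $N$ be large.
 \begin{enumerate}
  \item For $|u|\le\kappa$ we have $\E\exp\big(u(\Psi_1-\Psi_2)\big)\le C\exp(Cu^2N)$.
  \item For $r\ge0$ we have $\Prob\big(|\lambda^1_1-m_N|\ge r\big)\le C\exp(-\kappa r^2/N)$. In
  particular, $s_N^2\le CN$.
  \item For each $k$, the vectors $(\lambda^k-m_N)/\sqrt N$ are tight as $N\to\infty$.
 \end{enumerate}
\end{proposition}

To prove them, we let the weights vary from row to row while keeping $\Delta$ fixed. Put
$\theta_*=\log t$, and for $\theta$ near $\theta_*$ put
$$
 c(\theta)=\big(1+e^{2\theta}-2\Delta e^\theta\big)^{1/2},\qquad g(\theta)=\frac{d}{d\theta}\log c(\theta).
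$$
Give the $j^{th}$ row of the base the weights $(1,e^{\theta_j},c(\theta_j))$, and leave the rest of
the domain unchanged. Let $Z(\theta_1,\dots,\theta_N)$ be the partition function. Let $B_j$ and
$\Gamma_j$ be the numbers of $b$-- and $c$--vertices in row $j$. The \emph{score} of this row is the
derivative of the logarithm of its weight,
$$
 S_j=B_j+g(\theta_j)\Gamma_j,\qquad\text{so that}\qquad \E S_j=\partial_{\theta_j}\log Z .
$$

\begin{lemma}\label{lemma_YB}
 The function $Z$ is symmetric near $(\theta_*,\dots,\theta_*)$. Suppose that two rows have
 parameters $\theta$ and $\theta'$ within $\kappa$ of $\theta_*$, and the other $N-2$ rows have
 parameter $\theta_*$. Let $S$ be the score of the row with parameter $\theta$, and let $S_*$ be the
 score of any of the other $N-2$ rows. Then, for large $N$,
 $$
  |\E S-\E S_*|\le C\,|\theta-\theta_*|\,N .
 $$
\end{lemma}

We first deduce the proposition, and return to the lemma afterwards.

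\begin{proof}[Proof of Proposition \ref{proposition_tightness}]
 Define
 \begin{equation}\label{eq_f}
  f(u)=\log\frac{Z(\theta_*+u,\theta_*-u,\theta_*,\dots,\theta_*)}{Z(\theta_*,\dots,\theta_*)} .
 \end{equation}
 The derivative $f'(u)$ is the difference of the expected scores of the two perturbed rows. Lemma
 \ref{lemma_YB} compares each of them with $\E S_*$, so $|f'(u)|\le C|u|N$ and $f(u)\le Cu^2N$. On
 the other hand, by Lemma \ref{lemma_weight} the perturbation multiplies the weight of a
 configuration by $e^{u(\Psi_1-\Psi_2)}$ times a factor bounded away from $0$. This proves part 1.

 Write $\lambda^2=(x,y)$ and $d=y-x$. Given $\lambda^2$, the law of $\lambda^1_1$ is within a
 constant factor of the uniform law on $\{x,\dots,y\}$. Since $\Psi_1-\Psi_2=2\lambda^1_1-x-y$, we
 have $|\Psi_1-\Psi_2|\ge d/2$ with conditional probability at least $\kappa$. Apply part 1 with $u$
 equal to a small multiple of $\pm r/N$. Since $d\le AN$, we get
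 \begin{equation}\label{eq_gap}
  \Prob(d\ge r)\le C\exp(-\kappa r^2/N),\qquad r\ge0 .
 \end{equation}

 To control the position of the pair, we use Proposition \ref{proposition_exchange} with $k=2$ and
 $p(x)=t^x$. By \eqref{eq_F2}, it says that for $I<J$
 \begin{equation}\label{eq_exchange2}
  \E\Big[\frac{\mathbf 1_{x,y\in I}}{\varphi(d)}\Big]\;\E\Big[\frac{\mathbf 1_{x,y\in J}}{\varphi(d)}\Big]
  \le\Big(\E\Big[\frac{\mathbf 1_{x\in I,\;y\in J}}{\varphi(d)}\Big]\Big)^2 .
 \end{equation}
 Let $z$ be a median of $\lambda^1_1$, and choose a constant $C_0$ with
 $\Prob(d>C_0\sqrt N)\le1/4$. For $r\ge\sqrt N$ take
 $$
  I=(-\infty,\,z+C_0\sqrt N],\qquad J=[z+C_0\sqrt N+r,\,\infty).
 $$
 With probability at least $1/4$ we have $\lambda^1_1\le z$ and $d\le C_0\sqrt N$. So the first
 factor in \eqref{eq_exchange2} is at least $\kappa/\sqrt N$. The second factor is at least
 $\kappa\,\Prob(x\in J,\,d\le r)/r$. The right side is at most $C\,\Prob(d\ge r)^2/r^2$. Hence,
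 $$
  \Prob\big(\lambda^1_1\ge z+C_0\sqrt N+2r\big)\le\Prob(d>r)+\Prob(x\in J,\,d\le r)\le C\,\Prob(d\ge r).
 $$
 The left tail is estimated in the same way. Together with \eqref{eq_gap}, this shows that
 $|m_N-z|\le C\sqrt N$ and proves part 2.

 For part 3 we reduce level $k$ to level $1$, as in \cite[Section 3]{G}. Let
 $L=\max_i|\lambda^k_i-m_N|$. We claim that there are $\delta,L_0>0$, depending on $k$, such that
 $$
  \Prob\big(|\lambda^1_1-m_N|\ge\delta L\;\big|\;\lambda^k\big)\ge\tfrac12\qquad\text{whenever }L\ge L_0 .
 $$
 Otherwise, compactness and Lemma \ref{lemma_limit} would give a tuple $\xi\ne0$ for which the bottom
 entry of $\OO_\xi$ has an atom at $0$. But this entry is $\sum_i\xi_i|u_{1i}|^2$, which either is a
 non-zero constant or has a density. Part 3 now follows from part 2.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lemma_YB}]
 We recall the Yang--Baxter equation. Take two adjacent rows of the base, and two parameters
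 $\theta^-<\theta^+$ close to $\theta_*$. Write $t_\pm=e^{\theta^\pm}$. To insert a \emph{cross} at
 position $x\in\{0,\dots,M\}$, cut in half the two horizontal edges of these rows between columns $x$
 and $x+1$. The halves may have different states, but the number of occupied halves must be the same
 on both sides. The weight of the cross is
 $$
 \begin{cases}
  1-2\Delta t_-+t_-t_+, &\text{if it carries no paths or two paths,}\\
  c(\theta^-)\,c(\theta^+), &\text{if it carries one path, which stays in its row,}\\
  t_+-t_-, &\text{if it carries one path, which jumps to the other row.}
 \end{cases}
 $$
 All three weights are positive, and the first two are close to $c^2$. To the left of the cross, the
 lower row has parameter $\theta^-$ and the upper row has parameter $\theta^+$. To the right of the
 cross, they are interchanged.

 The Yang--Baxter equation \cite[Section 9.6]{Bax} concerns the cross together with the two vertices
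 of a neighboring column. For any states of the six external edges, the total weight of this triple
 does not change when the cross is moved to the other side of the column.

 At $x=0$ the cross carries two paths, and at $x=M$ it carries none. In both cases its weight is
 $1-2\Delta t_-+t_-t_+$. What remains is the model without a cross, in which the lower row has
 parameter $\theta^+$ in the first case and $\theta^-$ in the second. This proves that $Z$ is
 symmetric. Denote the expectations in these two models by $\E^+$ and $\E^-$.

 Let $\E_x$ be the expectation in the model with the cross at $x$, and let $q_x$ be the probability
 of a jump in this model. Moving the cross to $M$, we see that the part of the two rows to the left
 of the cross has the same law under $\E_x$ as under $\E^-$. Moving it to $0$, we see that the part
 to the right has the same law as under $\E^+$. Both statements hold jointly with the vertical edges
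 just below the two rows. We draw two consequences.

 \smallskip

 \emph{The jumps control the difference of scores.} In the lower row, let $\eta_x\in\{0,1\}$ be the
 state of the horizontal edge between columns $x$ and $x+1$. Let $\chi_x$ be the state of the
 vertical edge entering column $x$ from below. The numbers of $b$-- and $c$--vertices in this row are
 $$
  B=\sum_x\big((1-\chi_x)\eta_x+\chi_x(1-\eta_x)\big),\qquad
  \Gamma=\sum_x(1-2\chi_x)(\eta_{x-1}-\eta_x).
 $$
 Under $\E_x$ the two halves of the edge $\eta_x$ agree unless there is a jump. So the laws of
 $(\chi,\eta_x)$ under $\E^-$ and $\E^+$ are within $q_x$ of each other in total variation. The
 values of $g$ at the two parameters differ by $O(\theta^+-\theta^-)$, and $\Gamma\le M$. Therefore,
 the score of the lower row satisfies
 \begin{equation}\label{eq_first}
  \big|\E^+S_{\rm lower}-\E^-S_{\rm lower}\big|\le C\sum_xq_x+C(\theta^+-\theta^-)M .
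 \end{equation}

 \smallskip

 \emph{The jumps measure a displacement.} Choose one of the two parameters and call it $\theta$. Let
 $S^{\le x}$ be the contribution of columns $1,\dots,x$ to the score of the row which has this
 parameter. In the model with the cross at $x$, vary $\theta$ in the cross and in columns
 $1,\dots,x$ only. We may still move the cross to position $0$. Differentiating the logarithm of the
 partition function before and after this move, we get
 $$
  \E^-S^{\le x}+\E_x\big[\partial_\theta\log(\text{weight of the cross})\big]
  =\E^+S^{\le x}+\partial_\theta\log(1-2\Delta t_-+t_-t_+).
 $$
 All the logarithmic derivatives of the cross weights are bounded, except for that of the jump. The
 latter is $e^\theta/(t_+-t_-)$ if $\theta=\theta^+$, and $-e^\theta/(t_+-t_-)$ if $\theta=\theta^-$.
 Let $\E^{\rm low}$ and $\E^{\rm up}$ refer to the models without a cross in which $\theta$ is the
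 parameter of the lower, respectively the upper, row. In both cases we obtain
 \begin{equation}\label{eq_second}
  \E^{\rm low}S^{\le x}-\E^{\rm up}S^{\le x}=\frac{e^\theta}{t_+-t_-}\,q_x+O(1).
 \end{equation}

 \smallskip

 We can now finish the proof, assuming as we may that $\theta\ne\theta_*$. By the symmetry of $Z$,
 the expectations $\E S$ and $\E S_*$ do not depend on the order of the rows. Put $\theta'$ in the
 first row, and move $\theta$ step by step from row $2$ to row $N$. Let $q_{x,j}$ be the jump
 probability for the step from row $j$ to row $j+1$, in which
 $\{\theta^-,\theta^+\}=\{\theta,\theta_*\}$.

 Sum \eqref{eq_second} over $j=2,\dots,N-1$. The left side telescopes, and $|S^{\le x}|\le CM$.
 Hence, for every $x$,
 $$
  \sum_{j=2}^{N-1}q_{x,j}\le C|\theta-\theta_*|(M+N).
 $$
 Sum over $x$ and recall that $M\le AN$. We find a step $j$ for which
 $\sum_xq_{x,j}\le C|\theta-\theta_*|N$. For this step the left side of \eqref{eq_first} equals
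 $|\E S-\E S_*|$, and the lemma follows.
\end{proof}

\section{Lower bound on the variance}\label{Section_variance}

\begin{proposition}\label{proposition_variance}
 If \eqref{eq_range} holds, then $s_N^2\ge\kappa N$ for all large $N$.
\end{proposition}

The proof relies on the fact that the base cannot be frozen.

\begin{lemma}\label{lemma_corners}
 If $\Delta<1$, then $\E(\Gamma_1+\dots+\Gamma_N)\ge\kappa N^2$ for all large $N$.
\end{lemma}

\begin{proof}[Proof of Proposition \ref{proposition_variance}]
 By the symmetry of $Z$, the two perturbed parameters in \eqref{eq_f} can be placed in any two
 adjacent rows. Differentiating twice, we get for each $j<N$
 \begin{equation}\label{eq_f2}
  f''(0)=\Var(S_j-S_{j+1})+g'(\theta_*)\,\E(\Gamma_j+\Gamma_{j+1}).
 \end{equation}
 A direct computation gives
 $$
  g'(\theta_*)=\frac{t\,\big(2t-\Delta(1+t^2)\big)}{c^4},
 $$
 which is positive precisely under \eqref{eq_range}. Condition \eqref{eq_range} also implies
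 $\Delta<1$. Averaging \eqref{eq_f2} over $j$ and using Lemma \ref{lemma_corners}, we obtain
 $f''(0)\ge\kappa N$.

 Now take $j=1$ and let $d=\lambda^2_2-\lambda^2_1$. By Lemma \ref{lemma_weight},
 $S_1-S_2=\Psi_1-\Psi_2+O(1)$ and $\Gamma_1+\Gamma_2\le4$. Also $|\Psi_1-\Psi_2|\le d$. So
 $f''(0)\le2\,\E d^2+C$. Finally, the conditional variance of $\lambda^1_1$ given $\lambda^2$ is at
 least $\kappa d^2$, whence $s_N^2\ge\kappa\,\E d^2$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lemma_corners}]
 We prove the bound conditionally on $\lambda^N=\lambda$. Reflecting a triangle interchanges $n_a$
 and $n_b$ in \eqref{eq_weight}. This amounts to interchanging $a$ and $b$, so we may assume that
 $t\le1$. Omit the factor in \eqref{eq_weight} which depends only on $\lambda$. The weight of a
 triangle becomes $t^{2n_b}c^\Gamma$, where $\Gamma=\Gamma_1+\dots+\Gamma_N$.

 Take a triangle with top row $(1,\dots,N)$ and replace each entry $i$ by $\lambda_i$. This map is
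 injective, and it preserves $n_a$ and $n_b$. Hence, the total weight of the triangles with top row
 $\lambda$ is at least the DWBC partition function $Z_N(1,t,c)$.

 We claim that $Z_N(1,t,c)\ge e^{\kappa_0N^2}$ for some $\kappa_0>0$ and all large $N$. Since $Z_N$
 increases with $c$, it is enough to consider $|\Delta|<1$. Up to a common factor, the weights are
 then $a=\sin(\gamma-\tau)$, $b=\sin(\gamma+\tau)$, $c=\sin2\gamma$ with $|\tau|<\gamma<\pi/2$. For
 these weights Bleher and Fokin \cite{BF} proved that
 $$
  \lim_{N\to\infty}Z_N(a,b,c)^{1/N^2}=\frac{\pi ab}{2\gamma\cos(\pi\tau/2\gamma)} .
 $$
 The ratio of this limit to $a$ equals $\beta\sin w/\sin(\beta w)$, where $\beta=\pi/2\gamma>1$ and
 $w=\gamma+\tau\in(0,\pi/\beta)$. It exceeds $1$, because $\sin x/x$ decreases on $(0,\pi)$. The
 claim follows.

 A configuration in the base is determined by the positions of its $c$--vertices. Therefore, the
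 triangles with $\Gamma\le\eps N^2$ have total weight at most
 $$
  \max(1,c)^{\eps N^2}\sum_{j\le\eps N^2}\binom{MN}{j}.
 $$
 For small $\eps=\eps(t,\Delta,A)$ this is at most $e^{\kappa_0N^2/2}$. So $\Gamma>\eps N^2$ with
 conditional probability at least $1-e^{-\kappa_0N^2/2}$.
\end{proof}

\section{Proofs of Theorems \ref{theorem_main} and \ref{theorem_general}}\label{Section_proof}

By Proposition \ref{proposition_variance}, Theorem \ref{theorem_main} is a consequence of Theorem
\ref{theorem_general}. The upper bound on $s_N^2$ is contained in Proposition
\ref{proposition_tightness}. So let $\Delta\le1$ and $\liminf s_N^2/N>0$.

By Proposition \ref{proposition_tightness}, the arrays \eqref{eq_rescaled} are tight. Let $\xi$ be
their limit along a subsequence. Part 2 of that proposition gives uniform integrability, so
$\xi^1_1$ has mean $0$ and variance $1$. By part 1 and Fatou's lemma, $2\xi^1_1-\xi^2_1-\xi^2_2$ has
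finite exponential moments of all orders. By Lemma \ref{lemma_limit}, the array $\xi$ is Gibbs. Lemma
\ref{lemma_mixture} now shows that $\xi$ comes from a matrix $\mu\,{\rm Id}+\sqrt v\,G$ with a random
pair $(\mu,v)$.

Let us check that $v>0$ almost surely. Suppose not, and let $\mu_0$ be a point in the support of
$\mu$ on the event $v=0$. Take disjoint compact intervals $I$ and $J$, in either order, with $\mu_0$
in the interior of $I$. Apply \eqref{eq_exchange2} to $m_N+s_NI$ and $m_N+s_NJ$, and multiply it by
$s_N^2$. The right side stays bounded. The factor corresponding to $I$, multiplied by $s_N$, tends to
infinity, because $\xi^2_1=\xi^2_2$ lies in the interior of $I$ with positive probability. So the
factor corresponding to $J$, multiplied by $s_N$, tends to $0$. This means that the probability that
both coordinates of $\xi^2$ lie in the interior of $J$ is zero. Since $J$ is any compact interval
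avoiding $\mu_0$, it follows that $v=0$ and $\mu=\mu_0$ almost surely. This contradicts
$\Var\,\xi^1_1=1$.

In particular, each $\xi^k$ has a density. We next verify the hypothesis of Proposition
\ref{proposition_criterion}. Fix $k$, compact intervals, and a continuous function $p>0$. Apply
Proposition \ref{proposition_exchange} to the rescaled intervals and to the function
$x\mapsto t^x\,p\big((x-m_N)/s_N\big)$. The resulting measure is proportional to
$$
 \frac{t^{|\lambda|}}{F_\lambda}\;\prod_ip\Big(\frac{\lambda_i-m_N}{s_N}\Big)\;\Prob(\lambda^k=\lambda).
$$
On the left side of \eqref{eq_exchange}, discard the tuples with
$\lambda_k-\lambda_{k-1}<\eps s_N$, which only decreases it. Formula \eqref{eq_Fk} applies to all the
remaining tuples on both sides. Letting $N\to\infty$ and then $\eps\to0$, we obtain
\eqref{eq_exchange} for the measure \eqref{eq_nu}.

By Proposition \ref{proposition_criterion}, $\mu$ and $v$ are deterministic. They are the mean and
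the variance of $\xi^1_1$, so $\mu=0$ and $v=1$. Thus, every subsequential limit of
\eqref{eq_rescaled} is the GUE--corners process, and both theorems are proved.

\end{document}
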